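\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\del}{\partial}
\newcommand{\G}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\nm}[1]{\llbracket #1\rrbracket}
\newcommand{\br}{\langle}
\newcommand{\kt}{\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dfc}{def}

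\begin{document}

\title{Generic Regularity of $\Z_2$-Harmonic Spinors away from Codimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For generic smooth parameters on an $n$-manifold, this article shows that every $\Z_2$-harmonic spinor or 1-form has a smooth, non-degenerate singular set away from a closed set of Hausdorff dimension at most $n-3$. On a 3-manifold the exceptional set is countable. The same holds throughout generic finite-dimensional families of parameters. This confirms Taubes's prediction of generic regularity up to codimension three. No Fredholm theory is available for an arbitrary singular set, and the proof is instead local. It establishes expansions to all orders at points where zeros of higher order accumulate, then shows that these expansions are incompatible with a rapidly oscillating perturbation. The expansions also show that, for all smooth parameters, the singular set is covered by countably many smooth submanifolds of codimension two, up to a set of dimension at most $n-3$.
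\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To turn a compactness theorem in gauge theory into a compactification of the moduli space, one must know which limiting objects occur for generic parameters and then reverse the limit by gluing. For generalized Seiberg--Witten equations the limiting objects are often $\Z_2$-harmonic spinors. They appear in C.~Taubes's compactness theorems for $\mathrm{PSL}(2,\C)$ connections and the Vafa--Witten equations \cite{Taubes3,Taubes4,TaubesVW}, and in the theorem of Haydys--Walpuski for Seiberg--Witten monopoles with two spinors \cite{HW}.

G.~Parker solved the gluing problem for two-spinor monopoles in \cite{Gluing}. That construction, like the deformation theory in \cite{Takahashi,Donaldson,Deformations,HPW}, assumes that the singular set is smooth and that the spinor vanishes to order exactly $\frac12$ along it. The compactness theorems provide neither property. Taubes predicted that the singular set is smooth for generic parameters, and non-degeneracy is expected to be generic as well; see \cite[Secs.~1.4--1.5]{Gluing}. This article proves both statements away from a set of codimension three.

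\subsection{$\Z_2$-Harmonic Spinors}

Let $(Y,g)$ be a closed Riemannian manifold of dimension $n\geq3$, carrying a Clifford module with a compatible connection. A {\bf $\Z_2$-harmonic spinor} on a connected open set $U\subseteq Y$ consists of a closed set $\cZ\subsetneq U$, a real Euclidean line bundle on $U-\cZ$, and a solution $\Phi$ of the Dirac equation twisted by that line bundle. It is required that $\nabla\Phi\in L^2_{loc}(U)$ and that $|\Phi|$ extend to a locally H\"older function on $U$ with zero set $\cZ$. The {\bf singular set} $\cZ$ thus contains the ordinary zeros as well as the branch points.

The {\bf order} of $\Phi$ at $y$ is
\[
\ord(y)=\sup\big\{d \ \big|\ \|\Phi\|_{L^2(B_s(y))}=O(s^{d+n/2})\text{ as }s\to0\big\}.
\]
It equals the limit of the frequency function. It is finite, upper semi-continuous, and positive exactly on $\cZ$; see \cite[Sec.~3]{TaubesZero} and \cite[Sec.~2]{LPZ}. Write $\cZ=\cZ_{\rm reg}\sqcup\cZ_{\rm irr}$, where $\cZ_{\rm reg}$ is the set of points of order $\frac12$. The notation is justified by a theorem of Li--Parise--Zhang.

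\begin{thm}[{\cite[Thms.~1 and 2]{LPZ}}]\label{LPZ}
Near a point of order $\frac12$, the set $\cZ$ is a smooth submanifold of codimension 2, all of whose points have order $\frac12$.
\end{thm}

\noindent (The theorem is stated there for the branch locus. Nearby zeros have order less than $1$, so they are branch points.) In particular $\cZ_{\rm irr}$ is closed.

We consider three settings, each with a space $\mathcal P$ of smooth parameters.
\begin{enumerate}
\item[(I)] Spinors twisted by an auxiliary bundle with a metric connection $B$. Here $\mathcal P$ is either the space of pairs $(g,B)$, or the space of metrics with $B$ fixed. Untwisted spinors are included.
\item[(II)] Spinors twisted by an $SU(2)$-bundle, with $g$ fixed and $\mathcal P$ the space of connections $B$.
\item[(III)] Solutions of $(d+d^\star)\Phi=0$ which are 1-forms, or self-dual 2-forms when $n=4$. Here $\mathcal P$ is the space of metrics.
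\end{enumerate}

\subsection{The Genericity Problem}

In dimensions 3 and 4, Taubes \cite{TaubesZero} showed that the branch locus has a dense open subset which is a $C^1$ submanifold, and that $2\ord(y)\in\N$ outside a set of codimension 3. B.~Zhang \cite{Zhang} showed that $\cZ$ is rectifiable, and Krummel--Wickramasekera \cite{KW} had obtained rectifiability and first-order asymptotics for two-valued harmonic functions.

For general smooth parameters, $\cZ_{\rm irr}$ need not be small. It is all of $\cZ$ for the form $\mathrm{Re}(z^{3/2}dz)$. Chen--He \cite{ChenHe} construct a smooth metric in dimension 3 for which the branch locus fails to be smooth along a Cantor set, and it is reported in \cite[Sec.~1]{LPZ} that this set can have positive length.

Existing results on perturbations begin from a solution with a known structure. Smooth non-degenerate solutions have a good deformation theory \cite{Donaldson,Deformations,HPW}, and He--Salm \cite{HeSalm} deform a class of degenerate 1-forms with smooth singular set to non-degenerate ones. A genericity theorem must treat all solutions at once, with no prior control of their singular sets. The Sard--Smale theorem does not apply in this situation.

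\subsection{Main Results}

\begin{thm}\label{main}
In each of the settings {\rm(I)--(III)}, let $\mathcal T$ be a compact manifold, possibly with boundary or a single point. There is a residual set of smooth families $\mathcal T\to\mathcal P$ with the following property. For every parameter in the family, and every $\Z_2$-harmonic spinor for that parameter on any connected open subset of $Y$,
\begin{enumerate}
\item[(A)] $\cZ_{\rm irr}$ has Hausdorff dimension at most $n-3$;
\item[(B)] $\cZ_{\rm irr}$ is countable if $n=3$.
\end{enumerate}
Thus, away from this closed set, $\cZ$ is a smooth submanifold of codimension 2 along which $\Phi$ vanishes to order exactly $\frac12$.
\end{thm}

The proof rests on an expansion to all orders, Theorem \ref{expansion}, which requires no genericity. It also gives the following.

\begin{thm}\label{rectifiable}
For any smooth Dirac operator, the singular set of a $\Z_2$-harmonic spinor is contained in the union of countably many $C^\infty$ submanifolds of codimension 2 and a set of Hausdorff dimension at most $n-3$. The latter is countable if $n=3$.
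\end{thm}

\begin{rem}
Since $\cZ_{\rm irr}$ contains the ordinary zeros, the number $n-3$ in Theorem \ref{main} cannot be lowered in general. A harmonic 1-form on a closed 3-manifold that does not fiber over $S^1$ must vanish somewhere, and transverse zeros of self-dual 2-forms form circles. We do not determine whether $\cZ_{\rm irr}$ generically contains branch points, such as the conical points of \cite{TaubesWu}. That part of Taubes's prediction is not addressed here.
\end{rem}

\subsection{Limits of Monopoles}

Wall-crossing concerns paths of parameters, which is the reason for allowing families in Theorem \ref{main}. By \cite{HW}, a sequence of two-spinor monopoles on a closed 3-manifold with convergent parameters and $\|\Psi_i\|_{L^2}\to\infty$ subconverges, after renormalization, to a $\Z_2$-harmonic spinor of type (I).

\begin{cor}
Along a generic path $(g_\tau,B_\tau)$, the singular set of every such limit is a smooth curve of points of order $\frac12$, away from a closed countable set.
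\end{cor}

\noindent The smoothness and non-degeneracy hypotheses of \cite{Gluing} therefore hold locally at all but countably many points. The corollary does not imply that the wall has codimension 1.

\subsection{Outline}

Section \ref{sec2} reduces the problem to {\it thick} points, where many zeros of the same order $N$ accumulate. The tangent cones at these points are cylinders $z^Nc$, and we must exclude $N\geq1$.

Section \ref{sec3} linearizes at such a cylinder. A nearby solution can have a complicated singular set, and its difference from the cylinder can concentrate on the axis. We allow this concentration and prove a Liouville theorem for the resulting measure. Section \ref{sec4} builds curved model solutions and a change of gauge that turns each of them into the flat cylinder. Section \ref{sec5} deduces expansions at thick points, with estimates that lose no derivatives. Section \ref{sec6} adds a plane wave of short wavelength to the parameter. At the scale of the wavelength, the wave produces a term of order $N-1$ along the axis whose coefficient is analytic and non-zero, whereas the expansion forces this coefficient to vanish to infinite order.

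Several ideas come from elsewhere. Blowing up relative to a cylinder is due to L.~Simon \cite{SimonCyl}, and was adapted to two-valued functions in \cite{KW,LPZ}. Using accumulating singular points to continue an expansion follows work on the obstacle problem \cite{FRS,FZ}. Blowing up where a weighted excess is largest is a variant of \cite{SimonSchauder}. The category argument is in the spirit of H.~Lewy's example \cite{Lewy}.

\section{Frequency and Thick Points}\label{sec2}

This section fixes the local setting and shows that most points of $\cZ$ are thick. Throughout, unmarked norms are $L^2$ norms, and we pass to subsequences without comment.

\subsection{The Local Setting}

Fix a real Euclidean Clifford module $V$ with skew-adjoint generators $e_1,\dots,e_n$, and let $D=\sum e_j\del_j$, so that $D^2=-\Delta$. In a chart and a suitable trivialization, a Dirac operator has the form
\[
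P=\sum e_jE_j+W,
\]
where $E_j$ is an orthonormal frame and $W$ is a smooth $\mathrm{End}(V)$-valued function. An affine change of coordinates {\bf normalizes} $P$ at any given point, meaning that the point becomes $0$ and $E_j(0)=\del_j$. Set $[P]=\sup(|\nabla E|+|W|)$. We write $P_i\to D$ when the frames converge in $C^1_{loc}$ and $W_i\to0$ in $C^0_{loc}$. A {\bf solution} is a $\Z_2$-harmonic spinor written in such coordinates. Rotations act on this setting through $\mathrm{Spin}(n)$ and preserve $D$.

A {\bf two-valued map} $\Psi$ is a locally Lipschitz $V$-valued section, twisted by a real Euclidean line bundle on the complement of a closed set $\cZ$, such that $\nabla\Psi\in L^2_{loc}$ and $|\Psi|$ extends continuously by $0$. Cut off where $|\Psi|$ is small and then mollify. Since $\int_{0<|\Psi|<t}|\nabla\Psi|^2\to0$ locally as $t\to0$, this exhibits $\Psi$ as an $H^1_{loc}$ limit of smooth sections vanishing near $\cZ$. {\it Every integration by parts formula whose terms are continuous in $H^1$ therefore holds for two-valued maps.} For instance, if $\Pi$ is an orthogonal projection of $V$ and $\chi\in C_c^\infty$, then
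\begin{equation}\label{ibp}
\int\br D\Psi,D(\chi\Pi\Psi)\kt=\int\br\nabla\Psi,\nabla(\chi\Pi\Psi)\kt .
\end{equation}
Replacing $\chi$ by $\chi^2$ gives
\begin{equation}\label{cacc}
\|\chi\nabla\Pi\Psi\|\leq C\|\chi D\Psi\|+C\||\nabla\chi|\,\Pi\Psi\|.
\end{equation}

Write $x=(z,w)$ with $z=x_1+ix_2=re^{i\theta}$ and $w=(x_3,\dots,x_n)$. The {\bf axis} is $\{z=0\}$. Make $V$ a complex vector space by letting $i$ act as $-e_1e_2$. Then
\[
D=2e_1\del_{\bar z}+D_w,\qquad D_w=\sum_{j\geq3}e_j\del_j,
\]
where $e_1$ is anti-linear and $D_w$ is complex linear. For $2N\in\N$, a {\bf cylinder} of degree $N$ is a rotation of $z^Nc$ with $0\neq c\in V$.

Given $N>0$, {\bf dilation} by $s$ replaces $\Phi,E,W$ by $s^{-N}\Phi(s\,\cdot)$, $E(s\,\cdot)$, $sW(s\,\cdot)$. Set
\[
\G(\Phi,\Phi')=\min_\pm|\Phi\pm\Phi'|,\qquad \nm{f}_s=s^{-N-n/2}\|f\|_{L^2(B_s)},\qquad \dfc(s)=\frac{\nm{(x\cdot\nabla-N)\Phi}_s}{\nm{\Phi}_s}.
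\]
We call $\dfc$ the {\bf defect}. If $H$ is zero or a cylinder of degree $N$, differentiating the dilates of $\Phi$ gives
\begin{equation}\label{slow}
\big|\nm{\G(\Phi,H)}_{s'}-\nm{\G(\Phi,H)}_{s}\big|\leq\int_s^{s'}\dfc(t)\,\nm{\Phi}_t\,\frac{dt}t\qquad(s<s').
\end{equation}

\subsection{Frequency}

The next lemma is a form of the frequency monotonicity in \cite{TaubesZero}. We include a proof because it will be applied to operators that converge with only finitely many derivatives.

\begin{lm}\label{frequency}
Let $\Phi_i$ be solutions on $B_1$ for normalized operators with $[P_i]\to0$. Suppose that $\liminf\ord_{\Phi_i}(0)\geq N$ and $\limsup\nm{\Phi_i}_1/\nm{\Phi_i}_{1/2}\leq1$. Then $\sup_{s\leq1/4}\dfc_{\Phi_i}(s)\to0$.
\end{lm}

\begin{proof}
Drop the index and put $\delta=[P]$, so that $|D\Phi|\leq C\delta(|x||\nabla\Phi|+|\Phi|)$. The operator $L=\sum_{j<l}e_je_l(x_j\del_l-x_l\del_j)$ is symmetric on $S^{n-1}$, and $L(L+n-2)$ is the non-negative spherical Laplacian. Moreover $x\cdot\nabla=L-(\sum x_je_j)D$. Let $\ph=\Phi(s\,\cdot)|_{S^{n-1}}$ and $h=\|\ph\|$, and denote $s\del_s$ by a dot.

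Integration by parts and the Poincar\'e inequality for $|\Phi|$ give
\[
s^{n-2}\br L\ph,\ph\kt=\int_{B_s}|\nabla\Phi|^2-|D\Phi|^2\geq\frac14\int_{B_s}|\nabla\Phi|^2-C\delta^2s^nh^2 .
\]
If $h(s)=0$, the middle integral vanishes and so $\Phi=0$ on $B_s$, which is impossible. Hence $\mathsf n=\br L\ph,\ph\kt/h^2$ is defined, and $\mathsf n\geq-1$. With $K=(L-\mathsf n)\ph/h$ we have
\[
\dot\ph=\mathsf n\ph+hK+f,\qquad\|f\|\leq C\delta s\,h\,(1+|\mathsf n|+\|K\|).
\]
The derivative of $\br L\ph,\ph\kt$ is $2\br L\ph,\dot\ph\kt$, so
\begin{equation}\label{mono}
\dot{\mathsf n}=2\|K\|^2+2\br K,f\kt/h\geq\|K\|^2-C\delta^2s^2(1+\mathsf n^2).
\end{equation}
In particular $\arctan\mathsf n+C\delta^2s^2$ is non-decreasing.

Suppose $\mathsf n(s_0)\leq N-2\e$ with $\e>0$ fixed and $\delta$ small. Then $\mathsf n\leq N-\e$ on $(0,s_0]$ and $\int_0^{s_0}\|K\|^2ds/s<\infty$. Integrating $\dot h/h=\mathsf n+\br\ph,f\kt/h^2$ gives $h\gtrsim s^{N-\e}$, contrary to the assumption on the order. Thus $\mathsf n\geq N-o(1)$ everywhere.

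Normalize $\nm{\Phi}_1=1$. By \eqref{cacc}, $|\Phi|$ converges in $L^2_{loc}(B_1)$, $h\to h_\infty$ locally uniformly on $(0,1)$, and $f\to0$ in $L^2_{loc}$. The identity
\[
(s^{-2N}h^2)\dot{}=2s^{-2N}\big((\mathsf n-N)h^2+\br\ph,f\kt\big)
\]
shows that $s^{-N}h_\infty$ is non-decreasing. The hypothesis on $\nm{\Phi}_{1/2}$ then forces it to be a positive constant. By the same identity, $\mathsf n\leq N+o(1)$ at some point of $[\frac14,\frac12]$. Now \eqref{mono} gives $\mathsf n=N+o(1)$ on $(0,\frac14]$ and $\int_0^{1/4}\|K\|^2ds/s=o(1)$. Therefore $\|\dot\ph-N\ph\|/h\to0$ in $L^2(ds/s)$, uniformly on intervals $[s/2,s]\subset(0,\frac14]$. On each such interval $h$ varies by a bounded factor, and summing over dyadic annuli proves the lemma.
\end{proof}

If $N=\ord(0)$, the definition of the order gives $\liminf_{s\to0}\nm{\Phi}_s/\nm{\Phi}_{s/2}\leq1$. Applying the lemma to dilates of $\Phi$ yields
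\begin{equation}\label{defzero}
\dfc(s)\to0\quad\text{as }s\to0.
\end{equation}

\begin{lm}\label{splitting}
Let $\Phi_i$ be solutions for $P_i\to D$ on balls exhausting $\R^n$, and suppose that $\nm{\Phi_i}_R$ converges to a positive limit independent of $R$. Let $A\ni0$ be a set, each point of which is a limit of points $q_i$ with $\liminf\ord_{\Phi_i}(q_i)\geq N$. If $\dim\mathrm{span}(A)\geq n-2$, then $2N\in\N$ and a subsequence converges in $L^2_{loc}$ to a cylinder whose axis contains $A$.
\end{lm}

\begin{proof}
By \eqref{cacc}, $\nabla\Phi_i$ is bounded in $L^2_{loc}$, so $D\Phi_i\to0$. For $q\in A$, apply Lemma \ref{frequency} on balls about $q_i$ whose radii tend slowly to infinity. This gives $((x-q)\cdot\nabla-N)\Phi_i\to0$ in $L^2_{loc}$. Since $0\in A$, also $q\cdot\nabla\Phi_i\to0$. After a rotation, $\nabla_w\Phi_i$ and hence $\del_{\bar z}\Phi_i$ tend to $0$.

The single-valued functions $\Phi_i\otimes_\C\Phi_i$ are bounded in $W^{1,1}_{loc}$. Their $L^1_{loc}$ limit is non-zero, invariant along $A$, holomorphic in $z$, and homogeneous of degree $2N$. It is therefore $z^{2N}c\otimes c$ with $2N\in\N$. Finally, $\G(\Phi,\Phi')^2\leq C|\Phi\otimes\Phi-\Phi'\otimes\Phi'|$.
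\end{proof}

\subsection{Thick Points}

If $n\geq4$, fix an exponent $\mathfrak h>n-3$, and let $\mathcal H^{\mathfrak h}_\infty$ be the Hausdorff content defined by sums of $\mathrm{diam}^{\mathfrak h}$.

\begin{defn}
A compact set $A$ with $0\in A\subseteq\overline B_1$ is {\bf large} if it contains a unit vector (when $n=3$), or if $\mathcal H^{\mathfrak h}_\infty(A)\geq\frac12$ (when $n\geq4$). A point of $\cZ$ is {\bf thick} if, in coordinates normalized there, the set
\[
A_d=\{x\in\overline B_1\ |\ \ord(dx)\geq\ord(0)\}
\]
is large for arbitrarily small $d>0$.
\end{defn}

Hausdorff limits of large sets are large, and a large set spans at least $n-2$ dimensions. If a polynomial on the axis is homogeneous or harmonic and vanishes on a large subset of the axis, then it is zero.

\begin{lm}\label{thick}
The order of a thick point lies in $\frac12\N$. The points of $\cZ$ that are not thick form a countable set if $n=3$, and an $\mathcal H^{\mathfrak h}$-null set if $n\geq4$.
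\end{lm}

\begin{proof}
By \eqref{slow} and \eqref{defzero}, Lemma \ref{splitting} applies to normalized dilates of $\Phi$ about any point of $\cZ$. Taking $A$ to be a limit of large sets $A_d$ gives the first claim. If $n=3$, a point that is not thick is a strict local maximum of $\ord$, and any function on a second countable space has countably many of these.

Let $n\geq4$. For any set $\Sigma$, $\mathcal H^{\mathfrak h}$-almost every $y\in\Sigma$ satisfies $\limsup_{d\to0}d^{-\mathfrak h}\mathcal H^{\mathfrak h}_\infty(\Sigma\cap\overline B_d(y))\geq1$ \cite[2.10.19]{Federer}. Apply this to the countably many sets $\{\ord\in I\}$, where $I$ is a closed interval with rational endpoints, possibly a point. Let $y\in\cZ$ lie outside the resulting null set. Using intervals shrinking to $\ord(y)$ in Lemma \ref{splitting} gives $2\ord(y)\in\N$. Taking $I=\{\ord(y)\}$ then shows that $y$ is thick.
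\end{proof}

\section{Linearization at a Cylinder}\label{sec3}

This section studies two-valued maps that are close to a cylinder and almost solve the flat equation. From now on $N\geq1$ and $k=2N\in\N$, and $\Theta=z^Nc$ with $|c|=1$. Note that $\Theta$ is locally Lipschitz.

\subsection{The Coercivity Estimate}

Write $\Psi=\alpha c+\beta$ with $\alpha\in\C$ and $\beta\perp\C c$. We call $\beta$ the {\bf transverse part}. Set
\[
G=\G(\Psi,\Theta),\qquad\zeta=\alpha/z^N,\qquad\varrho=\dist(\zeta,\{\pm1\}),\qquad T\Psi=(\nabla\beta,\ \del_{\bar z}\alpha,\ \nabla_w\alpha,\ z\del_z\alpha-N\alpha).
\]
Then $T\Theta=0$ and $G^2=r^{2N}\varrho^2+|\beta|^2$. For $j\geq3$, both $e_1e_j$ and $ie_1e_j$ are skew-adjoint and anti-linear, so
\begin{equation}\label{orth}
e_1e_j\C c\perp\C c,\qquad\text{and hence}\qquad|D(\alpha c)|^2=4|\del_{\bar z}\alpha|^2+|D_w(\alpha c)|^2 .
\end{equation}
Expanding the square, $|\nabla_w\alpha|^2-|D_w(\alpha c)|^2$ is $r^{2N}$ times a constant linear combination of the Jacobians of $\zeta$ in pairs of $w$-variables.

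Jacobians are estimated as follows. Let $\varpi$ be a smooth 1-form on $\C$ of linear growth, invariant under $\zeta\mapsto-\zeta$. If $\omega$ is a smooth weight with compact support off the axis, then Stokes's theorem gives
\begin{equation}\label{jac}
\Big|\int\omega\,(\zeta^*d\varpi)(\del_j,\del_l)\Big|\leq\int|\varpi(\zeta)|\big(|\del_j\omega||\del_l\zeta|+|\del_l\omega||\del_j\zeta|\big).
\end{equation}
We use two such forms. The first is $\varpi_1=\zeta_1d\zeta_2-d\big(\zeta_2\sin\frac{\pi\zeta_1}2\big)$, where $\zeta=\zeta_1+i\zeta_2$. Its derivative is the area form, and $|\varpi_1|\leq C\varrho$. For the second, multiply the area form by an even cutoff which is $0$ for $\varrho\leq\frac16$ and $1$ for $\varrho\geq\frac14$, and take an invariant primitive of linear growth. After subtracting the differential of an even compactly supported function, we obtain a primitive $\varpi_2$ that vanishes for $\varrho\leq\frac18$.

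\begin{lm}\label{coercive}
For every two-valued map $\Psi$ and $\chi\in C_c^\infty(B_R)$,
\[
\|\chi T\Psi\|\leq C_R\|\chi D\Psi\|+C_R\|(|\chi|+|\nabla\chi|)G\|.
\]
\end{lm}

\begin{proof}
The bound on $\nabla\beta$ is \eqref{cacc}. By \eqref{orth}, $\del_{\bar z}\alpha$ and $D_w(\alpha c)$ obey the same bound. Apply \eqref{jac} to $\varpi_1$ in the $w$-directions with $\omega=\chi^2r^{2N}$. The right side is at most $C\int|\chi||\nabla\chi|G|\nabla_w\alpha|$, which gives the bound on $\nabla_w\alpha$.

In the $z$-directions the Jacobian is $|\del_z\zeta|^2-|\del_{\bar z}\zeta|^2$. With $\omega=\chi^2r^{2N+2}$, the right side of \eqref{jac} is at most $C\int(|\chi|+|\nabla\chi|)G\cdot|\chi|r^{N+1}|\nabla_z\zeta|$. Since $r^{N+1}|\del_z\zeta|=|z\del_z\alpha-N\alpha|$ and $r^{N+1}|\del_{\bar z}\zeta|=r|\del_{\bar z}\alpha|$, this bounds the last component. In both steps one first multiplies $\chi$ by a cutoff in $r/t$ and then lets $t\to0$. The estimates are uniform in $t$ because $r\del_r$ of the cutoff is bounded.
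\end{proof}

\subsection{Jacobi Fields}

A {\bf Jacobi field} is a section $\psi=uc+v\in L^2_{loc}(\R^n)$, with the holonomy of $\Theta$ and transverse part $v$, such that $D\psi=0$ off the axis and
\begin{equation}\label{class}
\nabla v,\ \del_{\bar z}u,\ \nabla_wu\in L^2_{loc}(\R^n).
\end{equation}
A section $f$ with this holonomy has modes $f_j(r,w)e^{ij\theta}$ for $j\in N+\Z$. The {\bf lift} of a mode is $r^{-|j|}f_j$, regarded as a function on $\R^{2|j|+2}\times\R^{n-2}$ that is radial in the first factor. Lifting intertwines the Laplacians, preserves $L^2$ norms up to a constant, and takes $H^1$ to $H^1$. The set $r=0$ has zero capacity in the lifted space.

\begin{lm}\label{jacobi}
A Jacobi field is a sum $\sum_{m\in\Z}\psi_m$ of Jacobi fields that are homogeneous of degree $N+m$ and orthogonal in $L^2(B_s)$ for every $s$. Each $\psi_m$ is a finite sum of $V$-valued monomials $z^a\bar z^bw^l$ with $a,b\in\frac12\Z$, where either $a,b\geq0$ or $(a,b)=(-\frac12,0)$.
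\end{lm}

\begin{proof}
If an $H^1_{loc}$ section is harmonic off the axis, its modes lift to entire harmonic functions. Expanding these in homogeneous harmonic polynomials, which are polynomials in $r^2$ and $w$, gives an orthogonal expansion with $a,b\geq0$. This applies to $v$.

It also applies to $u$ with the mode $j=-\frac12$ removed. Indeed, after a radial cutoff, $f_j=(\del_r-j/r)u_j$ lies in $L^2$. For $j>0$ we have $u_j=-r^j\int_r^\infty t^{-j}f_j\,dt$. For $j\leq-1$ we have $u_j=r^j\int_0^rt^{-j}f_j\,dt$, because $r^j\notin L^2$. In both cases Hardy's inequality gives $\|ju_j/r\|\leq\|f_j\|$. For $j=0$, $\del_ru_0=f_0$. So these modes sum to an $H^1_{loc}$ section.

The remaining mode is $z^{-1/2}\mathsf a(r,w)$, where $\mathsf a$ is harmonic on the half-space $r>0$ in $\R^{n-1}$. By \eqref{orth}, the equation expresses $\del_{\bar z}u$ as a real linear combination of components of $\nabla_wv$. Thus $\del_r\mathsf a$ is a real linear combination of components of $r^{1/2}\nabla_wv_{\pm1/2}$, which are smooth and odd in $r$. Hence $\mathsf a$ extends to an even harmonic function. Its Taylor expansion is orthogonal on balls for the measure $r^{-1}\cdot r\,dr\,dw$. Collecting terms of equal degree completes the proof.
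\end{proof}

\subsection{Blow-up Limits}

\begin{defn}
A two-valued map is an {\bf $(\eta,\kappa)$-solution} if, almost everywhere,
\[
|D\Psi|\leq\eta\,(|T\Psi|+G)+\kappa\,(|\nabla\Psi|+|\Psi|+r^{N-1}).
\]
This property is preserved by dilations with $s\leq1$.
\end{defn}

In the next two results, $\Psi_i$ are defined on balls exhausting $\R^n$ and $\e_i\to0$. We assume that on each fixed ball $\Psi_i$ is an $(\eta_i,\kappa_i)$-solution with $\eta_i\to0$ and $\kappa_i+\|G_i\|=O(\e_i)$. The sign of $\Psi_i$ is chosen at each point so that $|\Psi_i-\Theta|=G_i$.

\begin{lm}\label{blowup}
There are a section $\psi=uc+v\in L^2_{loc}(\R^n)$ satisfying \eqref{class}, and a measure $\nu$ on the axis, such that along a subsequence
\[
\e_i^{-2}G_i^2\,dx\rightharpoonup|\psi|^2dx+\nu .
\]
Off the axis, $\e_i^{-1}(\Psi_i-\Theta)\to\psi$ and $\e_i^{-1}D\Psi_i\rightharpoonup D\psi$ in $L^2_{loc}$. If $\kappa_i=o(\e_i)$, then $\psi$ is a Jacobi field, and the limit of $\e_i^{-2}|D(\alpha_ic)|^2dx$ has no mass on the axis.
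\end{lm}

\begin{proof}
Lemma \ref{coercive} and \eqref{cacc} allow the derivative terms to be absorbed. Locally this gives
\begin{equation}\label{apriori}
\|D\Psi_i\|=O(\eta_i\e_i+\kappa_i),\qquad\|T\Psi_i\|=O(\e_i).
\end{equation}
On compact sets off the axis, $\varrho_i/\e_i$ and $|\beta_i|/\e_i$ are therefore bounded in $H^1$, and the measure of $\{\varrho_i\geq\frac14\}$ tends to $0$. Let $\chi_0$ be a cutoff equal to $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. Then $\e_i^{-1}\chi_0(\varrho_i)(\Psi_i-\Theta)$ has the holonomy of $\Theta$ and is bounded in $L^p$ for some $p>2$. Its gradient is bounded in $L^2$, apart from the term containing $\chi_0'$, which tends to $0$ in $L^1$. Rellich's theorem gives the limits, and \eqref{class} follows from lower semi-continuity.

If $\kappa_i=o(\e_i)$, then $D\psi=0$ by \eqref{apriori}. The functions $|\beta_i|/\e_i$ converge to $|v|$ in $L^2_{loc}(\R^n)$, so \eqref{ibp} gives $\e_i^{-2}|\nabla\beta_i|^2\rightharpoonup\frac12\Delta|v|^2$. This equals $|\nabla v|^2$, because $v\in H^1_{loc}$ is harmonic off a set of zero capacity. The last claim follows from $D(\alpha c)=D\Psi-D\beta$.
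\end{proof}

\subsection{The Concentration Measure}

Write $\nm{\nu}_s^2=s^{-2N-n}\nu(B_s)$.

\begin{prop}\label{liouville}
Suppose that $\kappa_i=o(\e_i)$. Then $\nu=0$ in either of the following cases.
\begin{enumerate}
\item[(A)] $\nm{\nu}_s\leq Cs^\tau$ for all $s>0$, with $\tau$ irrational.
\item[(B)] $\nu(B_s)$ grows at most polynomially, and $\nu(B_s(q))=o(s^{n-2})$ as $s\to0$ for every $q$ in a dilate of a large subset of the axis.
\end{enumerate}
\end{prop}

\begin{proof}
Set $t_i=\e_i^{1/(N+1)}$. We treat the core $r\lesssim t_i$ first, and then the neck $t_i\ll r\ll1$. All estimates are local in $w$.

{\it Step 1: the core.} Let $\tilde\alpha_i(z,w)=t_i^{-N}\alpha_i(t_iz,w)$. These functions are bounded in $L^2_{loc}$, and $\del_{\bar z}\tilde\alpha_i$ and $D_w(\tilde\alpha_ic)$ tend to $0$ in $L^2_{loc}$ by Lemma \ref{blowup}. Hence $D(\tilde\alpha_i^2c)\to0$ in $L^1_{loc}$. By ellipticity, $\tilde\alpha_i^2$ converges in $L^1_{loc}$ to a function
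\[
H=z^k+\sum_{j\geq0}c_j(w)z^j,
\]
whose coefficients satisfy $D_w(c_jc)=0$ and so are harmonic. By Fatou's lemma $\nu\geq\mathsf m\,dw$, where $\mathsf m(w)=\int_\C\dist(\sqrt H,\{\pm z^N\})^2$. Cauchy's formula gives
\[
|c_j|R^{j+2}\leq C_j\int_{|z|<R}|H-z^k|\leq C_j\big(\mathsf m+\mathsf m^{1/2}R^{N+1}\big).
\]
Letting $R\to\infty$ shows that $c_j=0$ for $j\geq k$. Taking $R^{k+2}=\mathsf m$ shows that $|c_j|^{(k+2)/(k-j)}\leq C\mathsf m$ for $j<k$.

In case (A), the mean value inequality bounds $\sup_{B_s}|c_j|$ by a fixed irrational power of $s$ for all $s>0$, so $c_j=0$. In case (B), $c_j$ is a harmonic polynomial vanishing on a dilate of a large set, so again $c_j=0$. Thus $H=z^k$, and for each fixed $R$,
\begin{equation}\label{core}
\int_{r\leq Rt_i}r^{2N}\varrho_i^2=o(\e_i^2).
\end{equation}

{\it Step 2: the neck.} On a dyadic shell $t\leq r\leq2t$, let $b_t=\int G_i^2+|T\Psi_i|^2$, so that $\sum b_t\leq C\e_i^2$. In the variables $(z/t,w)$ we have $\|\varrho_i\|^2_{H^1}\leq Ct^{-2N-2}b_t$. The Sobolev inequality, with an exponent $p>2$, gives
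\[
\int_{\{\varrho_i\geq1/8,\ r\geq Rt_i\}}r^{2N}\varrho_i^2\leq C\sum_{t\geq Rt_i}t^{2N+2}\big(t^{-2N-2}b_t\big)^{p/2}\leq C\e_i^2R^{-(N+1)(p-2)}.
\]
Together with \eqref{core}, this yields
\begin{equation}\label{bad}
\int_{\{\varrho_i\geq1/8\}}r^{2N}\varrho_i^2=o(\e_i^2).
\end{equation}
Now restrict to tubes $r<r_i$, where $r_i\to0$ so slowly that the restriction of $\e_i^{-2}r^{2N}\varrho_i^2\,dx$ converges to $\nu$. This is possible because $|\beta_i|/\e_i$ converges strongly. On these tubes $\|D_w(\alpha_ic)\|=o(\e_i)$. Applying \eqref{jac} to $\varpi_2$ in the $w$-directions, and using \eqref{apriori} and \eqref{bad}, gives
\[
\int_{\{\varrho_i\geq1/4\}}|\nabla_w\alpha_i|^2\leq C\int|D_w(\alpha_ic)|^2+C\int_{\{\varrho_i\geq1/8\}}r^N\varrho_i|\nabla_w\alpha_i|=o(\e_i^2).
\]

Regard $X_i=\e_i^{-1}\chi_0(\varrho_i)(\alpha_i-z^N)$ as a function of $w$ with values in the Hilbert space of $L^2$ sections over $\{|z|<r_i\}$. The last two estimates show that $\|X_i\|^2dw\rightharpoonup\nu$ and that $D_w(X_ic)\to0$ in $L^2$. On any ball, $X_i$ is therefore $o(1)$-close in $L^2$ to a harmonic function $X_i'$. The kernels $\br X_i'(w),X_i'(w')\kt$ subconverge to a positive semi-definite kernel that is harmonic in each variable. Hence $\nu=\|X\|^2dw$ on that ball, for a harmonic function $X$ with values in a Hilbert space.

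Expanding $X$ in homogeneous terms gives $\nu(B_s)=\sum_{l\geq0}m_ls^{2l+n-2}$ for all $s$, with $m_l\geq0$. In case (A) every $m_l$ vanishes. In case (B) only finitely many are non-zero, so $X$ is a harmonic polynomial. It vanishes on a dilate of a large set, and so is zero.
\end{proof}

\section{Model Solutions}\label{sec4}

This section constructs finite-dimensional families of approximate solutions that vanish to order $N$ along a curved submanifold, and reduces their linearization to Section \ref{sec3}.

\subsection{Models in Fermi Coordinates}

Let $\mathcal M$ be the span of the $V$-valued monomials $z^a\bar z^bw^l$ with $a,b\in\frac12\Z_{\geq0}$ and $a+b\in N+\Z_{\geq0}$. It is preserved by $\nabla_w$, by $\del_\theta$, and by polynomials with values in $\mathrm{End}_\R(V)$. Let
\[
\mathcal S=\{S\in\mathcal M\ |\ DS\in\mathcal M\}.
\]
An element of $\mathcal S$ has the form $z^Nc(w)$ plus terms with $a+b\geq N+1$. The map $D:\mathcal S\to\mathcal M$ lowers degree by one and is surjective: integrate in $\bar z$, and correct the error from $D_w$ by descending induction on the degree in $w$.

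Let $P'$ be an operator with polynomial coefficients, and let $\gamma:\R^{n-2}\to\C$ be a polynomial with $\gamma(0)=0$. All degrees are bounded, and $(P',\gamma)$ is assumed close enough to $(D,0)$ that what follows is defined on the ball under consideration. The frame of $P'$ determines a metric. Let $n_1,n_2$ be the normal frame of the graph of $\gamma$ obtained from $\del_1,\del_2$ by projection and Gram--Schmidt, and set
\[
F(z,w)=\exp_{(\gamma(w),w)}(x_1n_1+x_2n_2).
\]
Let $\mathsf g$ be the matrix of the metric pulled back by $F$. By Gauss's lemma, $\mathsf g$ fixes the vector $(x_1,x_2,0)$, and hence so does $\mathsf g^{-1/2}$. Each vector field $\mathsf g^{-1/2}\del_j-\del_j$ therefore annihilates $r^2$. By Hadamard's lemma it is a smooth combination of $\del_\theta$ and $\nabla_w$. Let $\lambda$ be the $\mathrm{Spin}(n)$-valued function near $1$ that relates the frame $\mathsf g^{-1/2}\del_j$ to the original one. Pulling back by $F$ and conjugating by $\lambda$ turns $P'$ into
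\begin{equation}\label{fermi}
P'_\gamma=D+A\nabla_w+A'\del_\theta+W'.
\end{equation}
The coefficients are smooth in $(x,P',\gamma)$, and they vanish when $(P',\gamma)=(D,0)$.

\begin{defn}
For $\mu=(\gamma,S)$ with $S\in\mathcal S$, the {\bf model} and its {\bf residual} are
\[
\Phi_\mu=(\lambda S)\circ F^{-1},\qquad\cR(\mu)=P'_\gamma S.
\]
Residuals are measured on fixed balls in the norm $|\cR|_*=\sup r^{-N}|\cR|$. By \eqref{fermi}, they depend smoothly on $(P',\mu)$ in this norm. The construction commutes with dilations.
\end{defn}

Differentiating at $(P',\mu)=(D,(0,\Theta))$ in a direction $p=(\dot\gamma,\dot S)$ gives, off the axis,
\begin{equation}\label{variation}
\psi_p=-N\dot\gamma\,z^{N-1}c+\dot\lambda\,\Theta+\dot S,
\end{equation}
where $\dot\lambda$ is a constant linear function of $\nabla\dot\gamma(w)$. The derivative of the residual is $D\psi_p$, which lies in $\mathcal M$ by \eqref{fermi}. Since $p\mapsto\psi_p$ is injective and $N\geq1$, for parameters near $(D,(0,\Theta))$ we have
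\begin{equation}\label{bilip}
C_s^{-1}|\mu-\mu'|\leq\nm{\G(\Phi_\mu,\Phi_{\mu'})}_s,\qquad\sup_{B_s}\G(\Phi_\mu,\Phi_{\mu'})\leq C_s|\mu-\mu'|.
\end{equation}

We say that $p$ has {\bf weight} $m\geq0$ if $\dot\gamma$ and $\dot S$ are homogeneous of degrees $m+1$ and $N+m$. Dilation by $s$ multiplies such a $p$ by $s^m$. Let
\[
\mathcal D_m=\{p\text{ of weight }m\ |\ D\psi_p=0\}.
\]
These spaces vary continuously with $c$, since $D$ is surjective. For $P'=D$, the models $\Phi_{(0,\Theta)+p}$ with $p\in\mathcal D_0$ small are exactly the cylinders near $\Theta$.

\begin{lm}\label{tangent}
Let $\psi$ be a homogeneous Jacobi field of degree $N+m$ with $m\geq0$. If its terms with $a+b<N$ have the form $f(w)z^{N-1}c$, then $\psi=\psi_p$ for some $p\in\mathcal D_m$.
\end{lm}

\begin{proof}
Take $\dot\gamma=-f/N$. By Lemma \ref{jacobi} and \eqref{variation}, $\dot S=\psi-\psi_{(\dot\gamma,0)}$ lies in $\mathcal M$. So does $D\dot S=-D\psi_{(\dot\gamma,0)}$, and hence $\dot S\in\mathcal S$.
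\end{proof}

\subsection{The Straightening Gauge}

\begin{defn}
An {\bf approximating sequence} consists of solutions $\Phi_i$ for $P_i\to D$ on exhausting balls, data $(P_i',\mu_i)\to(D,(0,\Theta))$, and numbers $\e_i\to0$, such that on each fixed ball
\[
\|\G(\Phi_i,\Phi_{\mu_i})\|=O(\e_i),\qquad\kappa_i:=|P_i-P_i'|_{C^0}+|\cR(\mu_i)|_*=O(\e_i).
\]
Here $|\cdot|_{C^0}$ is the norm of the coefficients. The sequence is {\bf unforced} if $\kappa_i=o(\e_i)$.
\end{defn}

\begin{lm}\label{straighten}
For an approximating sequence, there are $\mathrm{End}(V)$-valued functions $U_i\to1$ in $C^{0,1}_{loc}$ with $U_iS_i=\Theta$ and the following property. Let $\Psi_i=U_i\lambda_i^{-1}(\Phi_i\circ F_i)$. On each fixed ball there are $\eta_i\to0$ such that, for every $|z_0|\leq1$, the map $\Psi_i(z+z_0,w)$ is an $(\eta_i,\,C\kappa_i+\eta_i|z_0|)$-solution.
\end{lm}

\begin{proof}
Drop the index, and let $\eta$ be a multiple of the distance from $(P',\mu)$ to $(D,(0,\Theta))$. Write $S=z^Nc(w)+O(\eta r^{N+1})$. Choose a complex linear $U_0(w)$, within $O(\eta)$ of $1$ in $C^1$, with $U_0c(w)=c$. Set
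\[
U=U_0+|S|^{-2}\br S,\,\cdot\,\kt\,(\Theta-U_0S).
\]
This is single-valued, with $US=\Theta$, $|\nabla U|=O(\eta)$ and $U-U_0=O(\eta r)$.

The operator $\del_{\bar z}$ commutes with $U_0$. Moreover $\nabla_w\Psi$ and $r\nabla_z\Psi$ are bounded linear combinations of $T\Psi$ and $\Psi$. Hence \eqref{fermi} gives an identity of operators
\begin{equation}\label{conj}
(e_1U_0e_1^{-1})\,P'_\gamma\,U^{-1}=D+A_1T+A_2,\qquad|A_1|+|A_2|=O(\eta).
\end{equation}
Applying it to $\Theta$ shows that $|A_2\Theta|\leq C\kappa|\Theta|$. Since $|\Theta|\leq2|\Psi|$ wherever $G\leq|\Psi|$, we obtain $|A_2\Psi|\leq C\eta\min(G,|\Psi|)+C\kappa|\Psi|$. Applying \eqref{conj} to $\Psi$ and using $P\Phi=0$ now gives
\[
|D\Psi|\leq C\eta\big(|T\Psi|+\min(G,|\Psi|)\big)+C\kappa(|\nabla\Psi|+|\Psi|).
\]
Let $T',G',r'$ be defined using $z-z_0$ in place of $z$. Then $|T\Psi|\leq|T'\Psi|+|z_0||\nabla\Psi|$. Also $\min(G,|\Psi|)\leq G'+C|z_0|(r')^{N-1}$, as one sees by using $G$ where $r'\geq|z_0|$ and $|\Psi|$ where $r'\leq|z_0|$.
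\end{proof}

Lemma \ref{blowup} thus assigns a {\bf limit} $(\psi,\nu)$ to an approximating sequence. Since $G_i=(1+o(1))\,\G(\Phi_i,\Phi_{\mu_i})\circ F_i$, it follows from \eqref{bilip} that if $p_i\to p$, then
\begin{equation}\label{shift}
\e_i^{-2}\G(\Phi_i,\Phi_{\mu_i+\e_ip_i})^2dx\rightharpoonup|\psi-\psi_p|^2dx+\nu.
\end{equation}
If $|\cR(\mu_i)|_*=o(\e_i)$ and $\e_i^{-1}(P_i-P_i')\to\widetilde Q$ in $C^0_{loc}$, then \eqref{conj} and \eqref{apriori} show that
\begin{equation}\label{forced}
D\psi=-\widetilde Q\,\Theta\qquad\text{off the axis.}
\end{equation}

\subsection{Zeros of Order $N$}

For the rest of the article, fix an irrational number $\sigma\in(0,1)$. The next result shows that zeros of order $N$ survive in the limit, up to an infinitesimal translation.

\begin{prop}\label{vanishing}
Let $(\psi,\nu)$ be the limit of an unforced approximating sequence. Suppose that $\ord_{\Phi_i}(q_i)\geq N$ and that $q_i$ converges to a point $q$ of the axis. Then there is a $z_*\in\C$ such that, for $s\leq1$,
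\[
\int_{B_s(q)}|\psi+z_*z^{N-1}c|^2+\nu(B_s(q))\leq Cs^{2N+n-2\sigma}.
\]
\end{prop}

\begin{proof}
Write $F_i^{-1}(q_i)=(z_i,w_i)$, and set
\[
\Psi_i'=\Psi_i(z+z_i,w+w_i),\qquad\e_i'=\e_i+|z_i|,\qquad\mathfrak e_i(s)=\nm{\G(\Psi_i',\Theta)}_s.
\]
Then $\mathfrak e_i(1)=O(\e_i')$, and $\Psi_i'$ is an $(o(1),o(\e_i'))$-solution on $B_1$. Since $\Phi_i\to\Theta$ and $\Theta$ is homogeneous about $q$, Lemma \ref{frequency} shows that the defect of $\Phi_i$ about $q_i$ tends to $0$, uniformly on bounded scales. The same holds for $\Psi_i'$ about $0$. Indeed, $F_i$ changes the Euler field by $o(1)|x|^2$ and $U_i\lambda_i^{-1}$ has gradient $o(1)$, and the resulting errors are controlled by \eqref{cacc} and \eqref{slow}.

We claim that $\mathfrak e_i(s)\leq C\e_i's^{-\sigma}$ for $s\leq1$. The assumption on the order gives $s^\sigma\mathfrak e_i(s)\to0$ as $s\to0$, so this function attains its maximum at some $s_i$. If the claim fails, then $s_i\to0$, $\e_i'=o(\mathfrak e_i(s_i))$, and
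\begin{equation}\label{maxscale}
\mathfrak e_i(Rs_i)\leq R^{-\sigma}\mathfrak e_i(s_i)\qquad\text{whenever }Rs_i\leq1.
\end{equation}
By \eqref{slow}, $\mathfrak e_i(2s_i)-\mathfrak e_i(s_i)=o(1+\mathfrak e_i(s_i))$. With \eqref{maxscale}, this forces $\mathfrak e_i(s_i)\to0$. Apply Lemma \ref{blowup} to the dilates of $\Psi_i'$ by $s_i$, with $\mathfrak e_i(s_i)$ in place of $\e_i$. The limit satisfies $\nm{\psi'}_R^2+\nm{\nu'}_R^2\leq R^{-2\sigma}$ for all $R>0$, so it vanishes by Lemma \ref{jacobi} and Proposition \ref{liouville}(A). But it has mass at least $1$ on $\overline B_1$. This proves the claim.

Let $\e_i/\e_i'\to t$ and $z_i/\e_i'\to z'$, so that $t+|z'|=1$. The measures $(\e_i')^{-2}\G(\Psi_i',\Theta)^2dx$ converge to the translate by $-q$ of $|t\psi+Nz'z^{N-1}c|^2dx+t^2\nu$. Since $\nm{z^{N-1}c}_s$ is a multiple of $s^{-1}$, the claim excludes $t=0$. Take $z_*=Nz'/t$.
\end{proof}

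\section{Expansions at Thick Points}\label{sec5}

This section proves a pointwise Schauder estimate at thick points and deduces Theorem \ref{rectifiable}.

\subsection{The Expansion Theorem}

The {\bf $M$-jet} of a normalized operator is obtained by replacing $E$ and $W$ by their Taylor polynomials of degrees $M$ and $M-1$. Given such a jet $P'$, let $\cR_s(\mu)$ denote the residual of the data $(P',\mu)$ dilated by $s$. We call $\mu=(\gamma,S)$ an {\bf $m$-model} if $\mu-(0,\Theta)$ is a sum of terms of weights $1,\dots,m$, and $|\cR_s(\mu)|_*=O(s^{m+1})$.

\begin{thm}\label{expansion}
There is a $\delta>0$, depending only on $V$, $N$ and $\mathfrak h$, with the following property. Let $\Phi$ be a solution on $B_1$ for a normalized operator with $[P]\leq\delta$. Suppose that $0$ is a thick point of order $N$, and that $\dfc(s)\leq\delta$ for $s\leq1$.
\begin{enumerate}
\item[(A)] After a rotation and multiplication by a constant comparable to $\nm{\Phi}_1^{-1}$, there is a unit vector $c$ such that $\nm{\G(\Phi,z^Nc)}_s\leq Cs^{(1+\sigma)/2}$ for $s\leq1$.
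\item[(B)] Suppose also that $M\geq1$ and $\|E\|_{C^{M,\sigma}}+\|W\|_{C^{M-1,\sigma}}\leq\Lambda$. Then there is an $M$-model $\mu$ for the $M$-jet of $P$ such that
\[
|\mu|\leq C,\qquad|\cR_s(\mu)|_*\leq Cs^{M+1},\qquad\nm{\G(\Phi,\Phi_\mu)}_s\leq Cs^{M+\sigma}\qquad\text{for }s\leq s_0.
\]
\end{enumerate}
The constants $C,s_0$ depend only on $V,N,\mathfrak h$ and, in {\rm(B)}, on $M$ and $\Lambda$.
\end{thm}

\begin{proof}
Put $\sigma_0=(1+\sigma)/2$, and $\sigma_m=\sigma$ for $m\geq1$. We prove decay of order $s^{m+\sigma_m}$ successively for $m=0,\dots,M$.

{\it Step 1: the excess.} For $m=0$, let $\cE(s)$ be the infimum of $\nm{\G(\Phi,H)}_s/\nm{\Phi}_s$ over all cylinders $H$ of degree $N$, so that $\cE\leq1$. At this stage we take $P'=D$ and $s_0=1$, and all residuals vanish.

For $m\geq1$, let $P'$ be the $M$-jet of $P$. Assume there is a bounded $(m-1)$-model $\mu$ with $\nm{\G(\Phi,\Phi_\mu)}_s\leq Cs^{m-1+\sigma_{m-1}}$. When $m=1$ this follows from (A), with $\mu=(0,\Theta)$. Taylor expansion of \eqref{fermi} gives $\cR_s(\mu)=s^mf+O(s^{m+1})$, where $f\in\mathcal M$ has degree $N+m-1$. For $p$ of weight $m$, smooth dependence of the residual gives
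\begin{equation}\label{taylor}
\cR_s(\mu+p)=\cR_s(\mu)+s^mD\psi_p+O\big((s+s^m|p|)\,s^m|p|\big).
\end{equation}
Adding $(0,\dot S)$ with $D\dot S=-f$, we may assume that $\mu$ is an $m$-model obeying the same decay estimate. For small fixed $c_0$ and $s\leq s_0$, define
\[
\cE(s)=\min\big\{\nm{\G(\Phi,\Phi_{\mu+p})}_s\ \big|\ p\in\mathcal D_m,\ s^m|p|\leq c_0\big\},
\]
and let $p_s$ be a minimizer. By \eqref{bilip} and \eqref{taylor},
\begin{equation}\label{rough}
\cE(s)+s^m|p_s|\leq Cs^{m-1+\sigma_{m-1}},\qquad|\cR_s(\mu+p_s)|_*\leq Cs^{m+\sigma}.
\end{equation}
For $m=1$ the second bound uses $2\sigma_0=1+\sigma$. For every $m\geq0$, the dilates of $P$ and $P'$ by $s$ differ by $O(s^{m+\sigma_m})$.

{\it Step 2: a weighted bound.} Let $d$ be a scale at which $A_d$ is large, and define
\[
\omega(s)=\begin{cases}s^{m+\sigma_m}&s\geq d,\\ d^{\,m+\sigma_m}\,(s/d)^{m-1+\sigma/2}&s\leq d.\end{cases}
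\]
Note that $\omega(s)\geq s^{m+\sigma_m}$. Both exponents are irrational, and $m$ is the only integer between them. We claim that $\cE\leq C\omega$, with $C$ independent of $\Phi$, $P$ and $d$. For $m=0$ the claim includes the choice of $\delta$.

The ratio $\cE/\omega$ is bounded for each $\Phi$ and $d$, by \eqref{rough} or by $\cE\leq1$. If the claim fails, there is a sequence with $\sup\cE_i/\omega_i\to\infty$, and with $\delta_i\to0$ when $m=0$. Choose $s_i$ at which the ratio is at least half its supremum, and set $\e_i=\cE_i(s_i)$. Then $s_i^{m+\sigma_m}=o(\e_i)$, and in particular $s_i\to0$. Let $d_i/s_i\to d_\infty\in[0,\infty]$. For every $R>0$,
\begin{equation}\label{growth}
\limsup\frac{\cE_i(Rs_i)}{\e_i}\leq2\omega_\infty(R),\qquad\text{where }\ \omega_\infty(R)=\lim\frac{\omega_i(Rs_i)}{\omega_i(s_i)}.
\end{equation}
If $d_\infty\in\{0,\infty\}$, then $\omega_\infty$ is an irrational power of $R$. Otherwise the sets $(d_i/s_i)A_{d_i}$ converge to a dilate $A$ of a large set.

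We next check that $\e_i\to0$. For $m\geq1$ this is \eqref{rough}. For $m=0$ and $0<d_\infty<\infty$ it follows from Lemma \ref{splitting}. In the remaining case, \eqref{slow} gives $\cE_i(Rs_i)-\e_i\to0$, and we apply \eqref{growth} with $R$ chosen so that $2\omega_\infty(R)<1$.

Dilate by $s_i$, and let $\mu_i$ be the minimizing model at that scale. When $m=0$, also rotate and normalize. Then $\mu_i\to(0,\Theta)$ for some unit vector $c$. By \eqref{growth} and \eqref{bilip}, the minimizer at scale $Rs_i$ is $\mu_i+\e_ip_{i,R}$, where $p_{i,R}\to p_R\in\mathcal D_m$. Hence $\|\G(\Phi_i,\Phi_{\mu_i})\|=O(\e_i)$ on every ball, and by Step 1 we have an unforced approximating sequence. By \eqref{shift}, its limit obeys
\begin{equation}\label{limitgrowth}
\nm{\psi-\psi_{p_R}}_R^2+\nm{\nu}_R^2\leq C\omega_\infty(R)^2\qquad\text{for all }R>0.
\end{equation}
Letting $R\to0$ and $R\to\infty$, Lemma \ref{jacobi} shows that $\psi$ is homogeneous of degree $N+m$.

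Suppose that $d_\infty\in\{0,\infty\}$. Then $\inf\omega_\infty=0$, so \eqref{limitgrowth} gives $\psi=\psi_p$ with $p\in\mathcal D_m$. Proposition \ref{liouville}(A) gives $\nu=0$.

Suppose instead that $0<d_\infty<\infty$. By Lemma \ref{splitting}, $A$ lies in the axis, and Proposition \ref{vanishing} applies at each $q\in A$. Since $2N+n-2\sigma>n-2$, Proposition \ref{liouville}(B) gives $\nu=0$. Write $\psi=\sum z^a\bar z^bf_{ab}(w)$, with $f_{ab}$ homogeneous polynomials. The expansion of $\psi+z_*z^{N-1}c$ about $q$ has no term of degree at most $N-1$. Thus $f_{N-1,0}(q)\in\C c$, and $f_{ab}(q)=0$ for all other pairs with $a+b<N$. These identities hold on $A$, and so on the whole axis. By Lemma \ref{tangent}, again $\psi=\psi_p$ with $p\in\mathcal D_m$.

In either case, \eqref{shift} provides competitors showing that $\cE_i(s_i)=o(\e_i)$. This contradiction proves the claim.

{\it Step 3: conclusion.} Since $0$ is thick, we may let $d\to0$, which gives $\cE(s)\leq Cs^{m+\sigma_m}$.

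For $m=0$, the best cylinders at scales $s$ and $s/2$ differ by at most $Cs^{\sigma_0}\nm{\Phi}_s$. The ratio $\nm{\Phi}_{s/2}/\nm{\Phi}_s$ is therefore $1+O(s^{\sigma_0})$, and it lies in $[\frac12,2]$ by \eqref{slow}. Summing over dyadic scales proves (A).

For $m\geq1$, \eqref{bilip} gives $|p_s-p_{s'}|\leq Cs^\sigma$ when $s/2\leq s'\leq s$. Thus $p_s$ converges to a bounded $p_0$, with $|p_s-p_0|\leq Cs^\sigma$. It follows that $\nm{\G(\Phi,\Phi_{\mu+p_0})}_s\leq Cs^{m+\sigma}$. By \eqref{taylor}, $\mu+p_0$ is an $m$-model with uniform bounds. This completes the induction.
\end{proof}

\subsection{Smooth Rectifiability}

\begin{proof}[Proof of Theorem \ref{rectifiable}]
By Theorem \ref{LPZ} and Lemma \ref{thick}, applied with $\mathfrak h=n-3+1/l$ for $l\in\N$, it suffices to cover the thick points of a fixed order $N\geq1$. By \eqref{defzero}, these form a countable union of relatively compact sets $\Sigma$ on which Theorem \ref{expansion} applies at a uniform scale. We may assume that $\Sigma$ is small, and that the axes of its tangent cylinders are close to a fixed plane in a chart.

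For $y\in\Sigma$, the zero set of the $M$-model at $y$ is locally the graph of a function $f_{y,M}$ over this plane. Each derivative of $f_{y,M}$ is bounded uniformly in $y$. Let $y,y'\in\Sigma$ and $M,M'\geq M_0$, and let $d\geq|y-y'|$ be small. After dilation by $d$, the two models, multiplied by their normalizing constants, are $O(d^{M_0})$-close in $L^2$. They are uniformly Lipschitz, so they are $O(d^{2M_0/(n+2)})$-close uniformly. The norm of each is comparable to the $N^{\rm th}$ power of the distance to its zero set. Hence
\[
|f_{y,M}-f_{y',M'}|\leq Cd^{\,2M_0/((n+2)N)}
\]
on a ball of radius $2d$. Given $l$, interpolation shows that the derivatives of order at most $l$ agree to $O(d^{\,l})$, provided $M_0$ is large.

Taking $y=y'$ shows that the jets of $f_{y,M}$ at $y$ stabilize as $M\to\infty$. Taking $d=|y-y'|$ shows that $\Sigma$ is a Lipschitz graph over a subset of the plane, and that these jets form a $C^\infty$ Whitney field on the closure of that subset. Whitney's extension theorem places $\Sigma$ in a smooth graph.
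\end{proof}

\section{Oscillating Perturbations}\label{sec6}

This section shows that thick points of order $N\geq1$ do not occur for generic parameters.

\subsection{The Obstruction}

The {\bf datum} of a thick point $y$ consists of $y$, the inner product $g(y)$, and the normalized tangent cylinder from Theorem \ref{expansion}(A). The possible data form a locally compact, second countable space. Fix one datum, and choose a chart in which $g(y)$ is Euclidean and the cylinder is $\Theta=z^Nc$. For each metric, we trivialize the Clifford module using the frame $g^{-1/2}\del_j$. The coefficient $E$ is then a smooth function of $g$, and $W$ is a smooth function of $(x,g,\del g,B)$.

Let $\chi$ be a cutoff in the chart, equal to $1$ near $y$. For $M\geq2$ and $\rho>0$, consider the perturbations
\begin{equation}\label{wave}
\dot g_\rho=\rho^{M+\sigma}\chi\cos(x_3/\rho)\,(dx_1^2-dx_2^2)\qquad\text{or}\qquad\dot B_\rho=\rho^{M-1+\sigma}\chi\cos(x_3/\rho)\,\mathbf b\,dx_1.
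\end{equation}
The first is used in settings (I) and (III), and the second in (II). Here $\mathbf b\in\mathfrak{su}(2)$ is chosen with $\mathbf bc\notin\C c$, which is possible because $\mathfrak{su}(2)c$ has real dimension 3.

For a nearby datum, normalize the coordinates and rotate its cylinder into standard position, using maps close to the identity. After dilation by $\rho$, the perturbation changes the operator by $\rho^{M+\sigma}(Q+o(1))$ in $C^\infty_{loc}$, up to a translation of $Q$ along the axis. Here
\[
Q=\cos(\xi\cdot x)\,Q_1+\sin(\xi\cdot x)\,Q_2,
\]
where $Q_1,Q_2$ are constant coefficient operators of order at most $1$. The data $\xi,Q_1,Q_2,c$ depend continuously on the datum, and not on $M$. The component $\ell$ of $\xi$ along the axis is non-zero.

Fix a choice of $j=\pm(N-1)$. The $j^{\rm th}$ mode of the transverse part of $-DQ\Theta$ lifts to a function on $\R^k\times\R^{n-2}$ of the form
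\[
e^{i\ell\cdot w}h_+(r)+e^{-i\ell\cdot w}h_-(r),\qquad|h_\pm|\leq C(r+r^{-1}).
\]
Let $f_\pm=(|\ell|^2-\Delta_{\R^k})^{-1}h_\pm$, defined by convolution with the exponentially decaying Green's function. These functions are continuous and have polynomial growth.

\begin{defn}
The {\bf obstruction} of the datum is the pair $(f_+(0),f_-(0))$.
\end{defn}

It depends continuously on the datum, by dominated convergence. Translating $Q$ along the axis multiplies its entries by unit complex numbers.

\begin{lm}\label{obstruction}
For one choice of $j$, the obstruction is non-zero on a compact neighborhood $\mathcal O$ of the fixed datum.
\end{lm}

\begin{proof}
It suffices to consider the fixed datum, where $\xi\cdot x=x_3$. We show that for one choice of $j$ the functions $h_\pm$ are constant and not both zero. Then $f_\pm=h_\pm$.

(I) The tensor $\cos x_3\,(dx_1^2-dx_2^2)$ is trace-free and divergence-free. The zeroth order terms in the metric variation of the Dirac operator \cite{BG} involve only the trace and the divergence, so $Q=-\frac12\cos x_3\,(e_1\del_1-e_2\del_2)=-\cos x_3\,e_1\del_z$. Hence
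\[
-DQ\Theta=-2N(N-1)\cos x_3\,z^{N-2}c-N\sin x_3\,\bar z^{N-1}e_3e_1c.
\]
By \eqref{orth}, the second term is the transverse part.

(II) Here $Q=\cos x_3\,e_1\mathbf b$, and
\[
-DQ\Theta=2N\cos x_3\,z^{N-1}\mathbf bc+\sin x_3\,\bar z^Ne_3e_1\mathbf bc.
\]
The first term is the mode $j=N-1$, and its transverse part is non-zero.

(III) A cylinder that is a 1-form is closed and independent of $w$, so it has no components along the axis. After a rotation about the axis, it is $\Theta=\mathrm{Re}(z^Ndz)$, and $\C c=\mathrm{span}(dx_1,dx_2)$. Write $\mathsf h=\cos x_3\,(dx_1^2-dx_2^2)$. The form $\Theta+t\,du$ is harmonic to first order in $t$, for the Euclidean metric plus $t\mathsf h$, when
\[
\Delta u=\mathrm{div}(\mathsf h\Theta)=2N\cos x_3\,\mathrm{Re}\,z^{N-1}.
\]
This holds for $u=-2N\cos x_3\,\mathrm{Re}\,z^{N-1}$. In the orthonormal frame, the first variation of the form is $\psi_0=du-\frac12\mathsf h\Theta$. Thus $D\psi_0=-Q\Theta$, and $-DQ\Theta=-\Delta\psi_0=\psi_0$. Its transverse part is $2N\sin x_3\,\mathrm{Re}(z^{N-1})\,dx_3$.

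Self-dual harmonic 2-forms that are independent of $x_4$ correspond to harmonic 1-forms $\vartheta$ in dimension 3, by $\vartheta\mapsto\vartheta\wedge dx_4\pm\star_3\vartheta$ with the sign fixed by the orientation. This applies to the cylinder and to the perturbed product metric, so the same calculation covers that case.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For each $N\geq1$, cover the space of data by countably many neighborhoods $\mathcal O$ as in Lemma \ref{obstruction}. Fix $N$, $\mathcal O$, a rational $\mathfrak h>n-3$, and a rational $s_*>0$. Let $\mathcal B$ be the set of families containing a parameter with the following property: it admits a solution on the ball of radius $s_*$ about a thick point of order $N$, with datum in $\mathcal O$ and with $\dfc(s)\leq\delta$ for $s\leq s_*$.

\begin{prop}\label{nowheredense}
The set $\mathcal B$ is nowhere dense in the $C^\infty$ topology.
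\end{prop}

\begin{proof}
Suppose that $\overline{\mathcal B}$ contains a neighborhood of a family $\mathfrak p$. If $M$ is large, this neighborhood contains $\mathfrak p$ plus the perturbation \eqref{wave} for all small $\rho$. There are therefore $\rho_i\to0$ and families $\mathfrak p_i\to\mathfrak p$ in $C^\infty$ whose perturbations of wavelength $\rho_i$ lie in $\mathcal B$.

Let $\Phi_i$ and $P_i$ be the corresponding solutions and operators, normalized at the thick points, with tangent cylinders in standard position. We may assume that the data converge in $\mathcal O$. Set $\e_i=\rho_i^{M+\sigma}$. The unperturbed coefficients $E_i^0,W_i^0$ are bounded in every $C^l$, and
\begin{equation}\label{bounds}
\|E_i-E_i^0\|_{C^l}+\rho_i\|W_i-W_i^0\|_{C^l}\leq C_l\,\e_i\rho_i^{-l}\qquad\text{for all }l\geq0.
\end{equation}

{\it Step 1: the limit at the scale of the wavelength.} By \eqref{bounds} and interpolation, $(E_i,W_i)$ is bounded in $C^{M,\sigma}\times C^{M-1,\sigma}$. After a fixed dilation, Theorem \ref{expansion} applies uniformly. It gives $M$-models $\mu_i$ for the $M$-jets $P_i'$.

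Now dilate by $\rho_i$. For each $R$ and all large $i$,
\[
\nm{\G(\Phi_i,\Phi_{\mu_i})}_R\leq C\e_iR^{M+\sigma},
\]
and the residuals are $O(\rho_i^{M+1})=o(\e_i)$. Moreover $\e_i^{-1}(P_i-P_i')\to Q-Q'$. Here $Q$ is an axial translate of the operator belonging to the limiting datum, and $Q'$ has polynomial coefficients. We thus have an approximating sequence. Its limit $\psi$ has polynomial growth in $L^2$, and $-\Delta\psi=-D(Q-Q')\Theta$ off the axis by \eqref{forced}.

Let $\hat v$ be the lift of the $j^{\rm th}$ mode of the transverse part of $\psi$. By \eqref{class} it lies in $H^1_{loc}(\R^k\times\R^{n-2})$, so its equation holds across the set $r=0$ of zero capacity:
\[
-\Delta\hat v=e^{i\ell\cdot w}h_++e^{-i\ell\cdot w}h_-+h'.
\]
The term $h'$ comes from $Q'$, and is a finite sum of monomials $r^aw^l$ with integers $a\geq-1$. Since $\Delta_{\R^k}r^{a+2}=(a+2)(a+k)r^a$, it is the Laplacian of a polynomial in $(r,w)$. Liouville's theorem gives
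\[
\hat v=e^{i\ell\cdot w}f_+(r)+e^{-i\ell\cdot w}f_-(r)+(\text{a polynomial in }r,w).
\]
The obstruction is non-zero, so $\hat v(0,w)$ is a non-zero analytic function of $w$. Let $l_0<\infty$ be its order of vanishing at $w=0$.

{\it Step 2: a longer expansion.} Choose $M'>\max(M,l_0)$, and define $\rho_i'\to0$ by $(\rho_i')^{M'+\sigma}=\e_i$. Dilate the original data by $\rho_i/\rho_i'\to0$. Then \eqref{bounds} holds with $\rho_i'$ in place of $\rho_i$, so the coefficients are bounded in $C^{M',\sigma}\times C^{M'-1,\sigma}$. Theorem \ref{expansion} therefore applies uniformly with $M'$ in place of $M$. It gives $M'$-models $\mu_i'$ for the $M'$-jets $P_i''$. Dilating further by $\rho_i'$ returns us to the scale of Step 1, where
\[
\nm{\G(\Phi_i,\Phi_{\mu_i'})}_s\leq C\e_is^{M'+\sigma}\qquad\text{for }s\leq1.
\]
At this scale $\mu_i'\to(0,\Theta)$, and $P_i''-P_i'=O(\e_i)$ by \eqref{bounds}. Changing the operator by $O(\e_i)$ changes a model by $O(\e_i)$, so \eqref{bilip} gives $\mu_i'-\mu_i=O(\e_i)$. Hence, off the axis, $\e_i^{-1}(\Phi_{\mu_i'}-\Phi_{\mu_i})$ converges to
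\[
\psi'=-\dot F\cdot\nabla\Theta+\dot\lambda\,\Theta+\dot S,
\]
where $\dot F,\dot\lambda$ are smooth and $\dot S\in\mathcal S$. By Fatou's lemma, $\nm{\psi-\psi'}_s\leq Cs^{M'+\sigma}$.

Since $\nabla\Theta$ takes values in $\C c$, the transverse part of $\psi'$ is $r^N$ times a smooth function of $(r,\theta,w)$. The lift $\hat v'$ of its $j^{\rm th}$ mode is therefore smooth in $(r,w)$ and vanishes at $r=0$. The last estimate shows that the root mean square of $\hat v-\hat v'$ on $B_s\subset\R^k\times\R^{n-2}$ is $O(s^{M'+1})$.

On the other hand, all $w$-derivatives of $\hat v-\hat v'$ are continuous in $(r,w)$, and one of order $l_0$ is non-zero at the origin. Taylor's theorem in $w$, applied for each fixed $r\leq s/2$, bounds this root mean square below by a positive multiple of $s^{l_0}$ for small $s$. This contradicts $M'>l_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
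There are countably many sets $\mathcal B$, so the complement of their union is residual. For a family in this complement, \eqref{defzero} shows that no solution has a thick point of order at least $1$. By Lemma \ref{thick}, every thick point then has order $\frac12$, so $\cZ_{\rm irr}$ contains no thick points. The same lemma shows that $\cZ_{\rm irr}$ is countable if $n=3$, and that it is $\mathcal H^{\mathfrak h}$-null for every rational $\mathfrak h>n-3$ if $n\geq4$. The description of $\cZ_{\rm reg}$ is Theorem \ref{LPZ}.
\end{proof}

\end{document}
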